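\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Claim}[Th]{Claim}
\newtheorem{op}{Open Problem}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PlN}{\mathbb{P}_{\lambda}^{N^2}}
\newcommand{\phN}{\phi^{N^2}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MiFL}{\mathsf{MeanFL}}
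\newcommand{\MiLR}{\mathsf{MeanLR}}
\newcommand{\Span}{\mathsf{Span}}
\newcommand{\FSE}{\mathsf{FSE}}
\newcommand{\xm}{x_{\mathsf{mid}}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\spp}{\mathsf{p}}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\hG}{\widehat{\Gamma}}

\title{Scaling limit of the typical facet of an area-constrained\\ random walk and of a random-cluster droplet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
D'Alimonte and Panis proved that, for a random walk conditioned to enclose an area at least $N^2$, the facet of the convex hull met by a given ray has a length $\MiFL$ of order $N^{2/3}$, and that the walk crosses the ray at a distance $\MiLR$ of order $N^{1/3}$ from the boundary of the hull. We prove that these two quantities, and the whole piece of path under the facet, converge in law after rescaling. The limit is a Ferrari--Spohn excursion whose duration has an explicit density. We obtain the exact upper tails, $\exp(-(1+o(1))t^3/6)$ and $\exp(-(16+o(1))(t/3)^{3/2})$ in natural units, for all large deviations of sub-macroscopic size. We then prove that the same limit describes the typical facet of the droplet of the planar random-cluster model, for every $q\geq1$ and $p<p_c(q)$. This solves the two open problems posed by D'Alimonte and Panis.
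\end{abstract}

\section{Introduction}

When two phases of a planar lattice model coexist, a droplet of area $N^2$ of one phase inside the other is close to a dilate of a deterministic convex set, the Wulff shape~\cite{DKS}. On short scales its boundary looks like a random walk. The curvature of the first description and the noise of the second balance at length $N^{2/3}$ and width $N^{1/3}$, and the convex hull of the droplet gives an intrinsic way of observing this. For the subcritical random-cluster model, Alexander~\cite{Alex01} bounded an averaged distance between the boundary and its hull by $N^{1/3}$ times a power of $\log N$. Hammond~\cite{H1,H2,H3} then showed that the longest facet of the hull is of order $N^{2/3}(\log N)^{1/3}$, and that the largest distance to the hull is of order $N^{1/3}(\log N)^{2/3}$. In the introduction of~\cite{H3} he asked for the limiting law of the boundary at the scales $N^{2/3}$ and $N^{1/3}$.

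D'Alimonte and Panis~\cite{DP} turned from the extreme facets to a \emph{typical} one, in a random walk model of the droplet. Their main theorem states that $N^{-2/3}\MiFL$ and $N^{-1/3}\MiLR$ are tight in $(0,\infty)$. They bound the upper tails of these variables by $C\e^{-ct^{3/2}}$ and $C\e^{-ct^{6/5}}$, and they pose two problems. The first is to extend their theorem to the random-cluster droplet. The second is to construct a ``Ferrari--Spohn excursion'' and to prove that the path under the typical facet converges to it.

In this paper we replace tightness by convergence to an explicit law (Theorem~\ref{th:rw}). We show that the true tail exponents are $3$ and $3/2$, and we compute the constants (Theorem~\ref{th:tails}). Finally, we prove that the random-cluster droplet has the same scaling limit throughout the subcritical regime (Theorem~\ref{th:fk}). This settles both problems.

\subsection{Definition of the models and statement of the main results}

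\paragraph{The random walk model.} Let $\Lambda$ be the set of lattice paths in the first quadrant that join the $y$-axis to the $x$-axis by rightward and downward steps. Write $|\gamma|$ for the number of steps of $\gamma\in\Lambda$, and $\A(\gamma)$ for the area between $\gamma$ and the axes. For $0<\lambda<\frac12$, let $\Gamma$ be a sample of the probability measure
\[
\PlN[\gamma]\ \propto\ \lambda^{|\gamma|}\,\one\{\A(\gamma)\geq N^2\}.
\]
Let $\CC(\gamma)$ be the least concave majorant of $\gamma$, that is, the outer part of the boundary of the convex hull of $\gamma\cup\{0\}$. The Wulff shape of this model is
\[
K:=\{(x,y)\in[0,\infty)^2:\ \lambda(\e^x+\e^y)\leq1\}.
\]

\paragraph{The random-cluster droplet.} Let $q\geq1$ and $0<p<p_c(q)$, and let $\phi$ be the random-cluster measure on $\Z^2$. Let $\Gamma_0$ be the outermost open circuit around the origin, oriented counterclockwise. Let $\A(\Gamma_0)$ be the area it encloses, and $\CC(\Gamma_0)$ the boundary of its convex hull. As in~\cite[Section~5]{DP}, set $\phN:=\phi[\,\cdot\mid\A(\Gamma_0)\geq N^2]$. The inverse correlation length and the Wulff shape are
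\[
\tau(x):=-\lim_{n\to\infty}\tfrac1n\log\phi[0\leftrightarrow\lfloor nx\rfloor],\qquad K:=\{t\in\R^2:\ t\cdot x\leq\tau(x)\text{ for all }x\}.
\]
The curve $\partial K$ is analytic and has positive curvature~\cite{CIV}. We write $\chi(\bu)$ for its curvature at the point with unit tangent $\bu$.

\medskip
In both models we set
\begin{equation}\label{eq:scales}
w:=|K|^{1/2},\qquad \rho:=N/w,\qquad \fl(\chi):=(4\rho^2/\chi)^{1/3},\qquad \fr(\chi):=(2\rho\chi)^{1/3}.
\end{equation}
Thus $\rho K$ has area $N^2$. The maximal segments of $\CC(\gamma)$ are the \emph{facets} of $\gamma$. We fix a half-line $\Ray$ issued from the origin; in the random walk model it points into the open quadrant.

\begin{Def}[Mean facet and its picture]\label{def:picture}
The \emph{mean facet} $[\bg,\bd]$ of $\gamma$ is the facet met by $\Ray$ (the earlier one if there are two), oriented like $\gamma$. Let $\xm$ be the last point of $\gamma$ on $\Ray$, and set
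\[
\MiFL:=\Vert\bd-\bg\Vert,\qquad \MiLR:=\mathrm{dist}(\xm,\CC(\gamma)).
\]
Take orthonormal coordinates centred at $\bg$, with the first axis pointing to $\bd$ and the second into the hull. Divide the first coordinate by $\fl(\chi)$ and the second by $\fr(\chi)$. The \emph{picture} $\Pi(\gamma,\chi)$ is the triple formed by $\MiFL/\fl(\chi)$, the image of the arc of $\gamma$ from $\bg$ to $\bd$, and the image of $\xm$.
\end{Def}

Pictures are compared in the product metric, with the Hausdorff distance on the second component. When $\Ray$ is the diagonal, $\MiFL$ and $\MiLR$ are exactly the variables of~\cite{DP}.

We now describe the limit. Let $B$ be a standard two-sided Brownian motion and let
\[
X(s):=B(s)-s^2.
\]
Let $\overline X$ be the least concave majorant of $X$, and let $[G,D]$ be the maximal interval around $0$ on which $\overline X$ is affine. Set
\[
L:=D-G,\qquad \mathbf e(s):=(\overline X-X)(G+s)\ \ (0\leq s\leq L),\qquad R:=\mathbf e(-G),
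\]
and $\Pi:=(L,\ \text{graph of }\mathbf e,\ (-G,R))$.

\begin{Def}[Ferrari--Spohn excursion]
For $\ell>0$, $\FSE_\ell$ is the probability measure with density proportional to $\exp(-2\int_0^\ell f)$ with respect to the law of a Brownian excursion $f$ of duration~$\ell$.
\end{Def}

The name is justified in Remark~\ref{rem:FS}. Let $0>a_1>a_2>\cdots$ be the zeros of the Airy function, and define $\spp$ and $\sg$ by
\[
\spp(\ell):=2\sum_{n\geq1}\e^{2^{1/3}a_n\ell},\qquad \int_\R \e^{i\xi s}\sg(s)\,\dd s=\frac{2^{1/3}}{\Ai(i2^{-1/3}\xi)}.
\]
The next statement gathers facts about $X$ that are essentially known; see Section~\ref{sec:related}.

\begin{Prop}[Law of the limit]\label{prop:law}
The variable $L$ has density $\ell^2\,\spp(\ell)\,(\sg*\sg)(\ell)$ on $(0,\infty)$. Given $L$, the variable $-G$ is uniform on $(0,L)$, and $\mathbf e$ is independent of $G$ with law $\FSE_L$. In particular $L$ and $R$ are almost surely positive and finite.
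\end{Prop}

In the first two theorems, $\chi_*$ is the curvature of $\partial K$ at the point where $\Ray$ leaves $K$.

\begin{Th}[Scaling limit in the random walk model]\label{th:rw}
Let $0<\lambda<\frac12$. Under $\PlN$, the picture $\Pi(\Gamma,\chi_*)$ converges in law to $\Pi$. Moreover
\[
\Big(\frac{\MiFL}{\fl(\chi_*)},\frac{\MiLR}{\fr(\chi_*)}\Big)\xrightarrow[N\to\infty]{(d)}(L,R),
\]
and all moments converge. For the diagonal, $\chi_*=2^{-1/2}$, so that $\fl(\chi_*)=2^{5/6}(N/w)^{2/3}$ and $\fr(\chi_*)=2^{1/6}(N/w)^{1/3}$.
\end{Th}

\begin{Th}[Exact upper tails]\label{th:tails}
Let $0<\lambda<\frac12$. There exist $c,C>0$ such that
\begin{equation}\label{eq:tails1}
\PlN[\MiFL\geq tN^{2/3}]\leq C\e^{-ct^3},\qquad \PlN[\MiLR\geq tN^{1/3}]\leq C\e^{-ct^{3/2}},
\end{equation}
for $1\leq t\leq N^{1/3}$ and $1\leq t\leq N^{2/3}$ respectively. If $t=t_N\to\infty$, then
\begin{equation}\label{eq:tails2}
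\log\PlN[\MiFL\geq t\,\fl(\chi_*)]\sim-\frac{t^3}{6},\qquad \log\PlN[\MiLR\geq t\,\fr(\chi_*)]\sim-16\Big(\frac t3\Big)^{3/2},
\end{equation}
provided that $t=o(N^{1/3})$ and $t=o(N^{2/3})$ respectively.
\end{Th}

\begin{Th}[Scaling limit for the random-cluster droplet]\label{th:fk}
Let $q\geq1$ and $0<p<p_c(q)$, and let $\bu_N$ be the direction of the mean facet of $\Gamma_0$. Under $\phN$,
\[
\big(\bu_N,\ \Pi(\Gamma_0,\chi(\bu_N))\big)\xrightarrow[N\to\infty]{(d)}(\bu,\Pi).
\]
Here $\bu$ is independent of $\Pi$; it is the counterclockwise unit tangent to $\partial K$ at the point where $U+\Ray$ leaves $K$, for $U$ uniform in $K$. Moreover
\[
\Big(\frac{\MiFL}{N^{2/3}},\frac{\MiLR}{N^{1/3}}\Big)\xrightarrow[N\to\infty]{(d)}\Big(\Big(\frac{4}{w^2\chi(\bu)}\Big)^{1/3}L,\ \Big(\frac{2\chi(\bu)}{w}\Big)^{1/3}R\Big).
\]
\end{Th}

Since $L,R>0$, Theorem~\ref{th:rw} contains the main theorem of~\cite{DP}, and Theorem~\ref{th:fk} contains its extension to the droplet, which is Open Problem~1 there. Theorem~\ref{th:rw} and Proposition~\ref{prop:law} answer Open Problem~2.

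\subsection{Related works and known results}\label{sec:related}

The concave majorant of $X$ is a classical object. Groeneboom~\cite{G89,G11} described its vertices as a Markov process, and the density of $L$ is read off his formulas. It also governs Burgers turbulence with white noise initial data. In that setting Frachebourg and Martin~\cite{FM} computed the law of the shocks, and the area-tilted excursions appear in the work of Giraud~\cite{Gir}. The process $\overline X-X$ is also a standard limit in monotone estimation; see~\cite{LM} and its references. What is new here is the convergence of the two lattice models, and their tails at finite~$N$.

The Ferrari--Spohn diffusion was introduced in~\cite{FS}. It is the limit of area-tilted walks and of Ising interfaces above a prescribed flat wall~\cite{ISV,IOSV}; an area-tilted model in a wedge is studied in~\cite{DLZ}. Here the wall is the facet, so it is selected by the path itself. Exponential tilting of the area, combined with a local limit theorem, was used by Dobrushin and Hryniv~\cite{DH} for the fluctuations of order $N^{1/2}$, and by Melczer, Panova and Pemantle~\cite{MPP} to count partitions in a rectangle. We use the same device in Section~\ref{sec:rw}.

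For the droplet we rely on Hammond's regularity results~\cite{H1,H3} and on the Ornstein--Zernike theory of Campanino, Ioffe and Velenik~\cite{CIV}. We put the latter in renewal form by the method of Ott and Velenik~\cite{OV}.

\subsection{A tilting strategy}

Locally, the area constraint acts as the weight $\e^{\A/\rho}$. This weight turns a Brownian bridge into a Brownian bridge plus a parabola, which explains the process $X$. In the random walk model the weight makes the steps independent, and a local limit theorem shows that the remaining conditioning is invisible in windows of size $o(N)$.

For the droplet we have no such exact comparison. We use instead that, given the shape of the droplet, the origin is uniform inside it. It is then enough to prove a law of large numbers for the pictures along the boundary. There are about $N^{1/3}$ facets, and a violation of this law costs a factor $\exp(-cN^{1/3}/\log N)$, so any error of smaller order is harmless. We cut the circuit into $M\approx N^{1/3}/(\log N)^3$ pieces and lose a power of $N$ for each. The usual polygonal skeletons~\cite{DKS,Alex01} would lose a further factor $\exp(CN/M^2)$, which is too much. We avoid it by applying the Wulff inequality to a curve made of parabolic arcs, for which the curvature terms cancel exactly.

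\subsection{Open problems}

Our argument for the droplet averages over the position of the origin, and it gives no tail estimate at finite $N$. It therefore leaves the following question open.

\begin{op}
Prove Theorem~\textup{\ref{th:tails}} for the droplet, and prove the analogue of Theorem~\textup{\ref{th:fk}} for a ray issued from the centre of the droplet.
\end{op}

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} concerns the limit. Theorems~\ref{th:rw} and~\ref{th:tails} are proved in Section~\ref{sec:rw}, and Theorem~\ref{th:fk} in Section~\ref{sec:fk}; these two sections can be read independently. The appendices contain a local limit theorem and a Brownian approximation of long clusters.

\paragraph{Notations and conventions.} The constants $c,C>0$ may change from line to line. They depend only on the model, on $\Ray$ and on quantities declared fixed. We always take $N$ large. For a measure $\mu$ and a function $f$, $\mu[f]$ is the integral of $f$.

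\section{Preliminary results}\label{sec:prelim}

\subsection{The law of the limit}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:law}}]
Let $V(a)$ be the largest maximiser of $B(s)-(s-a)^2$. The jumps of $V$ are the maximal intervals on which $\overline X$ is affine. By~\cite[Corollary~3.3 and Theorem~4.1]{G89}, restated in~\cite[Section~2]{G11}, $V$ is a pure jump Markov process, $V(a)-a$ is stationary with density $\frac12\sg(s)\sg(-s)$, and at time $a$ the process jumps from $x$ to $y>x$ at rate
\[
2(y-x)\,\spp(y-x)\,\frac{\sg(y-a)}{\sg(x-a)}\,\dd y.
\]
The jumps therefore have intensity $(y-x)\spp(y-x)\sg(a-x)\sg(y-a)\,\dd a\,\dd x\,\dd y$. Since $\E[V(1)-V(0)]=1$, this gives $\int\ell^2\spp(\ell)(\sg*\sg)(\ell)\,\dd\ell=1$. Integrating the intensity over $a$, we see that $G<0<D$ almost surely, and that $(G,D)$ has density $(y-x)\spp(y-x)(\sg*\sg)(y-x)$ on $\{x<0<y\}$. This proves the assertions on $L$ and $G$.

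Let $W$ be a Brownian motion on $[-T,T]$ with $W(-T)=0$. Given its concave majorant $\overline W$, the restrictions $f_i$ of $\overline W-W$ to the facets are independent Brownian excursions~\cite{G83,BP}. By the Cameron--Martin formula, the law of $X-X(-T)$ on $[-T,T]$ has a density proportional to
\[
\exp\Big(-2TW(T)+2\int W\Big)=\exp\Big(-2T\overline W(T)+2\int\overline W\Big)\prod_i\exp\Big(-2\int f_i\Big).
\]
Hence, given the majorant of $X|_{[-T,T]}$, the excursion under a facet of width $\ell$ has law $\FSE_\ell$. The facet above $0$ is $[G,D]$ as soon as $T>\max(-G,D)$, so we conclude by letting $T\to\infty$.
\end{proof}

\begin{Rem}\label{rem:FS}
The Ferrari--Spohn diffusion is the Doob transform, by $\Ai(4^{1/3}x+a_1)$, of Brownian motion killed at $0$ and at rate $2x$. A Doob transform does not change bridges. The bridge of this diffusion from $x$ to $x'$ in time $\ell$ is thus a three-dimensional Bessel bridge weighted by $\exp(-2\int f)$. Bessel bridges are weakly continuous in their endpoints~\cite[Chapter~XI]{RY}, so this bridge converges to $\FSE_\ell$ as $x,x'\downarrow0$.
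\end{Rem}

\subsection{Stability of the mean facet}

Let $T\geq1$ and let $f$ be continuous on $[-T,T]$. A \emph{$T$-approximate facet} of $f$ is a triple $(g,d,\psi)$ such that $[g,d]\subset[-T,T]$ meets $[-1/T,1/T]$, the function $\psi$ is affine, and
\[
\psi\geq f-\tfrac1T\ \text{ on }[-T,T],\qquad \psi(g)\leq f(g)+\tfrac1T,\qquad\psi(d)\leq f(d)+\tfrac1T.
\]
Its picture is $\big(d-g,\ \{(s-g,(\psi-f)(s)):g\leq s\leq d\},\ (-g,(\psi-f)(0))\big)$.

\begin{Lemma}\label{lem:stab}
Almost surely, the supremum of the distances between $\Pi$ and the pictures of the $T$-approximate facets of $X$ tends to $0$ as $T\to\infty$.
\end{Lemma}

\begin{proof}
Adding the same affine function to $f$ and $\psi$ changes no picture. By Proposition~\ref{prop:law} we may thus replace $X$ by a function $f\leq0$ which vanishes only at $G<0<D$ and satisfies $f(s)/|s|\to-\infty$. Let $(g,d,\psi)$ be a $T$-approximate facet, with $T$ large. Then $\psi\geq-1/T$ at $G$ and at $D$. Also $\psi\leq1/T$ on $[g,d]$, hence at some point of $[-1/T,1/T]$. It follows that $|\psi(s)|\leq C_f(1+|s|)/T$ for all $s$. Therefore $f(s)/(1+|s|)\geq-(C_f+1)/T$ for $s\in\{g,d\}$, which forces $g$ and $d$ to approach $\{G,D\}$. As $g\leq1/T$ and $d\geq-1/T$, we get $g\to G$ and $d\to D$, uniformly in the choice of the triple.
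\end{proof}

\begin{Rem}\label{rem:LR}
The limit of $\MiLR$ can be read off the picture. Suppose that the pictures converge in law to $\Pi$, and that the hull contains a triangle with base $[\bg,\bd]$ and base angles bounded below. Since $G<0<D$, the projection of $\xm$ on the facet is at distance of order $N^{2/3}$ from both ends, while its height is of order $N^{1/3}$. With probability tending to $1$, the disc centred at $\xm$ and tangent to the facet then lies in the triangle, and $\MiLR$ equals this height.
\end{Rem}

\section{Analysis of the mean facet in the random walk model}\label{sec:rw}

\subsection{Comparison with independent steps}

We use the coordinates $u=x-y$ and $v=x+y$, and call $u$ the time. A path from $(0,a)$ to $(b,0)$ becomes the graph of a function $v$ on $[-a,b]$, and $\CC(\gamma)$ is the graph of its least concave majorant. For $k\in I:=(\Z+\frac12)\cap(-a,b)$, let $\sigma_k:=v(k+\frac12)-v(k-\frac12)\in\{\pm1\}$. The paths correspond to the sequences with $\sum\sigma_k=b-a$. Integrating $\A=\frac12\int(v-|u|)\,\dd u$ by parts gives
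\begin{equation}\label{eq:area}
\A=\frac{a^2+b^2}{4}-\frac12\sum_{k\in I}k\sigma_k,
\end{equation}
which we take as the definition of $\A$ for all $\sigma\in\{\pm1\}^I$. The curved part of $\partial K$ is the graph of $\Omega(u):=-2\log(2\lambda\cosh\frac u2)$ over $|u|\leq s_\lambda:=\log\frac{1-\lambda}{\lambda}$. Thus $\Omega'(u)=-\tanh\frac u2$ and
\begin{equation}\label{eq:w}
w^2=-\int_{-s_\lambda}^{s_\lambda}\log\big(\lambda(1+\e^{|u|})\big)\,\dd u.
\end{equation}

For $h\in\R$ and $\theta>0$, define the probability measure $\Q_{h,\theta}[\sigma]\propto\exp(h\sum\sigma_k+\theta\A)$. Under it the $\sigma_k$ are independent, with means $\tanh(h-\theta k/2)$. Let $\PP_{a,b}$ be $\PlN$ conditioned on the endpoints $(a,b)$. Then
\begin{equation}\label{eq:RN}
\frac{\dd\PP_{a,b}}{\dd\Q_{h,\theta}}=\frac{\Psi}{\Q_{h,\theta}[\Psi]},\qquad \Psi:=\one\Big\{\sum\sigma_k=b-a,\ \A\geq N^2\Big\}\,\e^{-\theta(\A-N^2)}.
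\end{equation}
For $J\subset I$, let $V_J:=\sum_{k\in J}(1,k+\frac12)\one\{\sigma_k=1\}\in\Z^2$. By~\eqref{eq:area} there is $z_*\in\Z^2$ such that
\begin{equation}\label{eq:Psi}
\Psi=\sum_{i\geq0}\e^{-\theta i}\,\one\{V_I=z_*-(0,i)\}.
\end{equation}
For $z\in\R^2$, write $\tilde z:=(N^{-1/2}z_1,N^{-3/2}z_2)$ and $|z|_N:=\Vert\tilde z\Vert$. The next lemma is proved in Appendix~\ref{app:llt}.

\begin{Lemma}[Local limit theorem]\label{lem:llt}
Fix $C_0>1$. Let $J\subset(\Z+\frac12)\cap[-C_0N,C_0N]$ contain at least $N/C_0$ consecutive half-integers, and let $(\sigma_k)_{k\in J}$ be independent signs with $|\E\sigma_k|\leq1-1/C_0$.
\begin{enumerate}[(i)]
\item The covariance matrix $\Sigma$ of $\tilde V_J$ has its eigenvalues in $[c,C]$. If $n_\Sigma$ is the centred Gaussian density with this covariance, then $N^2\PP[V_J=z]=n_\Sigma(\tilde z-\E\tilde V_J)+o(1)$, uniformly in $z\in\Z^2$.
\item Let $z\in\Z^2$ and $r:=|z-\E V_J|_N\leq c\sqrt N$. There is $\xi$ with $\Vert\xi\Vert\leq Cr$ such that $V_J$ has mean $z$ after tilting by $\exp(\xi\cdot\tilde V_J)$. Moreover $\PP[V_J=z]\geq cN^{-2}\e^{-Cr^2}$.
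\end{enumerate}
\end{Lemma}

Let $a_*:=s_\lambda\rho$. We call $(a,b)$ \emph{$\delta$-typical} if $|a-a_*|\leq\delta N$ and $|b-a_*|\leq\delta N$.

\begin{Lemma}[Location of the endpoints]\label{lem:ends}
Under $\PlN$, the endpoints equal $(a,b)$ with probability at most
\[
CN\exp\Big(-c\,\frac{(a-a_*)^2+(b-a_*)^2}{a+b}\Big).
\]
In particular, for $\delta\leq1$, they are $\delta$-typical with probability at least $1-CN^3\e^{-c\delta^2N}$.
\end{Lemma}

\begin{proof}
Let $n=a+b$, and let $Z(a,b)$ be $\lambda^n$ times the number of paths with these endpoints and $\A\geq N^2$. Index the steps by $j=k-\frac{b-a}{2}$. When $\sum\sigma_j=b-a$, formula~\eqref{eq:area} reads $\A=\frac{n^2}{8}-\frac{(b-a)^2}{8}-\frac12\sum j\sigma_j$. Take $\theta=2s_\lambda/n$, bound the area constraint by $\e^{\theta(\A-N^2)}$, and sum over all signs:
\[
Z(a,b)\leq\e^{-\theta N^2-\theta(b-a)^2/8}\cdot\lambda^n\e^{\theta n^2/8}\prod_j2\cosh\tfrac{\theta j}{2}.
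\]
Since $\log\cosh$ is convex, the sum over $j$ of $\log(2\cosh\frac{\theta j}2)$ is at most the corresponding integral over $[-\frac n2,\frac n2]$. By~\eqref{eq:w}, the second factor is then at most $\e^{-w^2/\theta}$. Hence
\[
Z(a,b)\leq\exp\Big(-2wN-\frac{w^2(n-2a_*)^2}{2s_\lambda n}-\frac{s_\lambda(b-a)^2}{4n}\Big).
\]
Now take $a=b=\lfloor a_*\rfloor$, $h=0$ and $\theta=1/\rho$. The mean path is within $O(1)$ of $\rho\Omega(\cdot/\rho)$, so $\sum\sigma_k$ has mean $0$ and $\A$ has mean $N^2+O(N)$. By~\eqref{eq:Psi} and Lemma~\ref{lem:llt}, $\Q_{0,\theta}[\Psi]\geq c/N$. Using~\eqref{eq:w} again,
\[
Z(a,a)=\e^{-\theta N^2}\,\Q_{0,\theta}[\Psi]\prod_{k\in I}\lambda(1+\e^{\theta|k|})\geq cN^{-1}\e^{-2wN}.
\]
The lemma follows by dividing the two bounds.
\end{proof}

Let $(a,b)$ be $\delta$-typical with $1/N\leq\delta\leq\delta_0$, where $\delta_0$ is a small constant. Under $\Q_{0,1/\rho}$ we have $|z_*-\E V_I|_N=O(\delta\sqrt N)$. Lemma~\ref{lem:llt}(ii) thus gives
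\[
h=O(\delta),\qquad\theta=(1+O(\delta))/\rho
\]
such that $V_I$ has mean $z_*$ under $\Q:=\Q_{h,\theta}$. We keep this choice for the rest of the section.

\begin{Lemma}[Comparison lemma]\label{lem:comp}
We have $\PP_{a,b}\leq CN\,\Q$. There is $\eps_0>0$ such that, for every interval $J\subset I$ with $|J|\leq\eps_0N$, the density $D_J$ of the law of $(\sigma_k)_{k\in J}$ under $\PP_{a,b}$ with respect to its law under $\Q$ satisfies
\[
c\exp\big(-C|V_J-\Q[V_J]|_N^2\big)\leq D_J\leq C.
\]
If $|J|=o(N)$, then $D_J\to1$ in $\Q$-probability.
\end{Lemma}

\begin{proof}
By~\eqref{eq:Psi} and Lemma~\ref{lem:llt}, $\Q[\Psi]\asymp1/N$. Together with~\eqref{eq:RN}, this gives the first assertion. With $y:=V_J-\Q[V_J]$ held fixed,
\[
D_J=\frac1{\Q[\Psi]}\sum_{i\geq0}\e^{-\theta i}\,\Q\big[V_{I\setminus J}=\Q[V_{I\setminus J}]-y-(0,i)\big].
\]
Apply Lemma~\ref{lem:llt} to $I\setminus J$. Part~(i) gives the upper bound. Since $|y|_N\leq C\eps_0\sqrt N$, part~(ii) applies to the terms $i\leq N$ and gives the lower bound. If $|J|=o(N)$, then $|y|_N\to0$ in probability, and the covariances of $\tilde V_I$ and $\tilde V_{I\setminus J}$ differ by $o(1)$. By part~(i), the sum and $\Q[\Psi]$ are then both $(1+o(1))\,n_\Sigma(0)/(\theta N^2)$.
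\end{proof}

\subsection{Upper bounds}

Under $\Q$ we start the path at $v(-a)=a$. Its mean $\bar v$ is concave, with second differences at most $-c/N$, and $\bar v=\rho\Omega(\cdot/\rho)+O(\delta N)$. Let $u_*$, $u_1$ and $u_2$ be the times at which $\Ray$ meets $\bar v$, $v$ and the majorant of $v$. Let $\Span$ be the smallest $n$ such that the facets above $u_1$ and $u_2$ lie above $[u_*-n,u_*+n]$.

\begin{Prop}\label{prop:upper}
For $\delta_0$-typical $(a,b)$ and $n\geq N^{2/3}$,
\begin{align}
\PP_{a,b}\big[|u_1-u_*|\vee|u_2-u_*|\geq x\big]&\leq CN\e^{-cx^2/N}\qquad(x>0),\label{eq:hit}\\
\PP_{a,b}[\Span\geq n]+\PP_{a,b}[\MiLR\geq n^2/N]&\leq C\e^{-cn^3/N^2}.\label{eq:span}
\end{align}
\end{Prop}

\begin{proof}
Since $\bar v$ is concave, the majorant of $v$ stays within $\max|v-\bar v|$ of $\bar v$. The three functions are $1$-Lipschitz, and $\Ray$ has an equation $u=c'v$ with $|c'|<1$. Hence $|u_i-u_*|\leq C\max|v-\bar v|$. Now~\eqref{eq:hit} follows from Hoeffding's maximal inequality and $\PP_{a,b}\leq CN\Q$.

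For~\eqref{eq:span} we may assume $n\leq CN$. Let $\mathrm{osc}(n)$ be the oscillation of $v-\bar v$ on $[u_*-n,u_*+n]\cap[-a,b]$. For fixed $c_1>0$,
\begin{equation}\label{eq:osc}
\PP_{a,b}[\mathrm{osc}(n)\geq c_1n^2/N]\leq C\e^{-cn^3/N^2}.
\end{equation}
Indeed, this holds under $\Q$ by Hoeffding's maximal inequality. The density is at most $C$ if $n\leq\eps_0N/3$; otherwise the factor $CN$ is absorbed by the exponential.

By~\eqref{eq:hit} we may assume $|u_i-u_*|<n/2$ for $i=1,2$. If $n'\leq\Span<2n'$ with $n'\geq n$, some facet of width at least $n'/2$ lies above $[u_*-2n',u_*+2n']$. At the middle of this facet, $v$ is below its chord, while $\bar v$ exceeds its own chord by at least $cn'^2/N$. So $\mathrm{osc}(2n')\geq cn'^2/N$. Summing~\eqref{eq:osc} over $n'=2^in$ bounds the first term of~\eqref{eq:span}. If $\Span<n$, the concavity of $\bar v$ shows that the vertical gap between $v$ and its majorant at time $u_1$ is at most $\mathrm{osc}(n)$. This gap bounds $\MiLR$, so~\eqref{eq:osc} also controls the second term.
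\end{proof}

Since $\MiFL\leq2\,\Span$, Proposition~\ref{prop:upper} and Lemma~\ref{lem:ends} with $\delta=\delta_0$ prove~\eqref{eq:tails1}. Both $\MiFL$ and $\MiLR$ are at most $a+b$, whose tail beyond $CN$ is exponential by Lemma~\ref{lem:ends}. All moments of the rescaled variables are therefore bounded in $N$.

\subsection{Convergence}\label{sec:conv}

Let $m\in(-1,1)$ be the slope of $\Omega$ at the point where $\Ray$ meets its graph, and put $\nu:=((1+m^2)/2)^{1/2}$. A segment of slope $m$ and unit width has length $\nu$ in the original plane. A unit vertical displacement has a component $1/(2\nu)$ normal to this segment. Since $\Omega''=-(1-m^2)/2$ at this point, $\chi_*=(1-m^2)/(4\nu^3)$. Define
\begin{equation}\label{eq:alphabeta}
\alpha:=\Big(\frac{16\rho^2}{1-m^2}\Big)^{1/3},\quad\beta:=\frac{4\rho}{\alpha},\qquad\text{so that}\quad\nu\alpha=\fl(\chi_*),\quad\frac{\beta}{2\nu}=\fr(\chi_*).
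\end{equation}
Fix a sequence of $\delta_N$-typical pairs $(a,b)$ with $\delta_N\to0$. Then $m_N:=\tanh(h-\theta u_*/2)\to m$. For $1\leq t=o(N^{1/3})$, set
\[
Y_t(s):=\frac{v(u_*+t\alpha s)-v(u_*)-m_Nt\alpha s}{t^2\beta}.
\]
Within distance $o(N)$ of $u_*$, the steps have variance $1-m^2+o(1)$ under $\Q$, and their mean decreases at rate $(1-m^2+o(1))/(2\rho)$. Hence, locally uniformly,
\begin{equation}\label{eq:Ymoments}
\Q[Y_t(s)]\to-s^2,\qquad t^3\,\mathrm{Var}_\Q\big(Y_t(s)-Y_t(s')\big)\to|s-s'|.
\end{equation}

\begin{proof}[Proof of Theorem~\textup{\ref{th:rw}}]
By Lemma~\ref{lem:ends} it suffices to work under $\PP_{a,b}$, along any sequence as above with $\delta_N=N^{-1/4}$. By~\eqref{eq:Ymoments} and the invariance principle for bounded independent steps, $Y_1\to X$ in law under $\Q$, locally uniformly. By Lemma~\ref{lem:comp} the same holds under $\PP_{a,b}$. We may assume that the convergence is almost sure.

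Fix $T$. By~\eqref{eq:hit}, $(u_i-u_*)/\alpha\to0$ in probability. By~\eqref{eq:span}, $\Span\leq T\alpha$ with probability at least $1-C\e^{-cT^3}$. On this event the rescaled mean facet is a triple $(g,d,\psi)$ with $[g,d]\subset[-T,T]$ and $\psi\geq Y_1$, with equality at $g$ and $d$. Up to an event of vanishing probability, it is thus a $T$-approximate facet of $X$. The slope of $\psi$ is bounded in terms of $\sup_{[-2T,2T]}|Y_1|$, so the true slope of the facet is $m+o(1)$. By~\eqref{eq:alphabeta} and $\beta/\alpha\to0$, the picture of $(g,d,\psi)$ is within $o(1)$ of $\Pi(\Gamma,\chi_*)$. Letting $N\to\infty$ and then $T\to\infty$, Lemma~\ref{lem:stab} gives $\Pi(\Gamma,\chi_*)\to\Pi$.

Remark~\ref{rem:LR}, applied to the triangle with apex $0$, gives the joint limit with $\MiLR$. The moments converge because they are all bounded.
\end{proof}

\subsection{Exact tails}

\begin{proof}[Proof of Theorem~\textup{\ref{th:tails}}]
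It remains to prove~\eqref{eq:tails2}. Let $t\to\infty$ with $t=o(N^{1/3})$. We must show that the events
\[
E_1:=\{\MiFL\geq t\,\fl(\chi_*)\},\qquad E_2:=\{\MiLR\geq t^2\,\fr(\chi_*)\}
\]
have probabilities $\exp(-(\frac16+o(1))t^3)$ and $\exp(-(16\cdot3^{-3/2}+o(1))t^3)$. Choose $\delta_N\to0$ with $\delta_N^2N/(t^3+\log N)\to\infty$. By Lemma~\ref{lem:ends} we may work along a sequence of $\delta_N$-typical pairs.

Under $\Q$, the restriction of $Y_t$ to a compact interval satisfies a large deviation principle for the uniform norm, with speed $t^3$ and rate
\[
\mathcal I(f)=\tfrac12\int(f'(s)+2s)^2\,\dd s.
\]
To see this, note that each step enters $t^3Y_t$ with a coefficient $O(t/\beta)=o(1)$. The limiting log-Laplace transforms of the finite-dimensional marginals are thus the Gaussian ones given by~\eqref{eq:Ymoments}, and the G\"artner--Ellis theorem applies~\cite{DZ}. Exponential tightness follows from Hoeffding's maximal inequality.

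By Proposition~\ref{prop:upper} and Lemma~\ref{lem:comp}, there are constants $A,A'$ such that, for every fixed $\eta'>0$, the event
\[
\mathcal G:=\Big\{\Span\leq At\alpha,\quad\sup_{[-2A,2A]}|Y_t|\leq A',\quad|u_1-u_*|\vee|u_2-u_*|\leq\eta't\alpha\Big\}
\]
has $\PP_{a,b}[\mathcal G^c]\leq\e^{-10t^3}$ for $N$ large. This is negligible for both estimates. On $\mathcal G$, the facets above $u_1$ and $u_2$ have slope $m_N+O(t\beta/\alpha)=m+o(1)$. Fix a small $\eta>0$.

\medskip\noindent\emph{Upper bounds.} On $E_1\cap\mathcal G$, $Y_t$ belongs to the closed set of functions $f$ that lie below their chord on some interval $[g,d]\subset[-A,A]$ of length $\ell\geq1-\eta$. Let $s_0$ be the midpoint. Integration by parts gives $\int_g^d(s-s_0)f'\,\dd s\geq0$. By the Cauchy--Schwarz inequality,
\[
\frac{\ell^3}{6}\leq\int_g^d(s-s_0)(f'+2s)\,\dd s\leq\Big(\frac{\ell^3}{12}\cdot2\mathcal I(f)\Big)^{1/2},
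\]
so $\mathcal I(f)\geq(1-\eta)^3/6$.

On $E_2\cap\mathcal G$, $Y_t$ belongs to the closed set of functions $f$ that lie at least $1-\eta$ below their chord over some $[g,d]\subset[-A,A]$, at some time $s\in(g,d)$. Put $P=(s-g)(d-s)$. The function $x\mapsto f(x)+x^2$ is then at least $1-\eta+P$ below its chord at time $s$. By the Cauchy--Schwarz inequality,
\[
(1-\eta+P)^2\leq2\mathcal I(f)\,\frac{P}{d-g}\leq\mathcal I(f)\sqrt P.
\]
Minimising over $P$ gives $\mathcal I(f)\geq16((1-\eta)/3)^{3/2}$. As $D_J\leq C$, both upper bounds follow.

\medskip\noindent\emph{Lower bounds.} Let $b_1=\frac12+\eta$ and $b_2=((1+\eta)/3)^{1/2}$. Define $f_i$ on $[-1,1]$ by $f_i(s)=-s^2$ for $|s|\geq b_i$, and otherwise by
\[
f_1(s)=-b_1^2-\eta(b_1^2-s^2),\qquad f_2(s)=-s^2-4b_2(b_2-|s|).
\]
Then $\mathcal I(f_1)=\frac43(1+\eta)^2b_1^3$ and $\mathcal I(f_2)=16b_2^3$, which tend to the required constants as $\eta\to0$. Let $\mathcal B_i$ be the event that $|Y_t-f_i|<\eta'$ on $[-1,1]$, with $\eta'$ small in terms of $\eta$. Let $J$ be the corresponding window of steps. On $\mathcal B_i$, summation by parts gives $|V_J-\Q[V_J]|_N^2=O(t^4\beta^2/N)=o(t^3)$. By Lemma~\ref{lem:comp},
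\[
\PP_{a,b}[\mathcal B_i]\geq\exp\big(-(\mathcal I(f_i)+o(1))t^3\big).
\]
On $\mathcal B_1\cap\mathcal G$, the restriction of $Y_t$ to $[-\frac{1+\eta}2,\frac{1+\eta}2]$ is strictly below the chord over $[-b_1,b_1]$. A single facet covers this interval, and it is the mean facet, so $E_1$ occurs. On $\mathcal B_2\cap\mathcal G$, the point $\xm$ is at least $(1+\eta/2)t^2\beta$ below the chord over $[-b_2,b_2]$. The triangle spanned by this chord and the origin lies in the hull, and its other two sides are at distance at least $ct\alpha\gg t^2\beta$ from $\xm$. So $E_2$ occurs. We conclude by letting $\eta\to0$.
\end{proof}

\section{Analysis of the mean facet of the random-cluster droplet}\label{sec:fk}

In this section $q\geq1$ and $0<p<p_c(q)$ are fixed, and
\[
T:=\log N,\qquad M:=\lfloor N^{1/3}T^{-3}\rfloor.
\]

\subsection{Regularity of the circuit and Brownian approximation}

Connectivities decay exponentially for all $p<p_c(q)$~\cite{BDC}, so the results quoted below apply. By~\cite[Theorem~A]{CIV} and supermultiplicativity,
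\begin{equation}\label{eq:OZ}
c\Vert x\Vert^{-1/2}\e^{-\tau(x)}\leq\phi[0\leftrightarrow x]\leq\e^{-\tau(x)}\qquad(x\neq0).
\end{equation}
The measure $\phi$ is ratio weak mixing~\cite[Theorem~3.4]{Alex98}: if two events depend on edge sets with vertex sets $S$ and $S'$, the probability of their intersection is the product of their probabilities up to a relative error $C\sum_{x\in S,y\in S'}\e^{-c\Vert x-y\Vert}$, provided that this is less than $1$. Consequently, if $W_1,\dots,W_M\geq0$ depend on regions of a ball of radius $CN$ whose mutual distances exceed a large multiple of $T$, then
\begin{equation}\label{eq:mix}
\phi\Big[\prod_iW_i\Big]\leq2^M\prod_i\phi[W_i].
\end{equation}
For a curve $\mathbf c$, write $\tau(\mathbf c):=\int\tau(\mathbf c')$. The set $K$ is invariant under quarter turns, so the Wulff inequality~\cite{DKS} reads
\begin{equation}\label{eq:wulff}
\tau(\mathbf c)\geq2w\A(\mathbf c)^{1/2}
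\end{equation}
for simple closed rectifiable curves, with equality for the dilates of $\partial K$.

The \emph{centre} $\mathrm{cen}(\gamma)$ of a circuit is the $z\in\Z^2$ that minimises the Hausdorff distance $d_H(\gamma,z+\rho\partial K)$, with ties broken lexicographically. Put $\hG:=\Gamma_0-\mathrm{cen}(\Gamma_0)$. Given constants $0<c_0<q_0/2$, a vertex $\bv$ of $\gamma$ is a \emph{regeneration site} if, for every $z\in\gamma\setminus\{\bv\}$ whose argument is within $c_0$ of that of $\bv$, the vector $z-\bv$ makes an angle at least $q_0$ with the line $\R\bv$.

\begin{Th}[Hammond]\label{th:hammond}
The following hold under $\phN$, for suitable $c_0$ and $q_0$.
\begin{enumerate}[(i)]
\item \textup{\cite[Proposition~1]{H1}} $N^{-1}d_H(\hG,\rho\partial K)\to0$ in probability.
\item \textup{\cite[Theorems~1.1 and~1.2]{H1}} With probability tending to $1$, all facets are shorter than $CN^{2/3}T^{1/3}$, and $\Gamma_0$ stays within $CN^{1/3}T^{2/3}$ of $\CC(\Gamma_0)$.
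\item \textup{\cite[Theorem~1.1]{H3}} Given $\mathrm{cen}(\Gamma_0)=0$, the probability that some sector of angle greater than $t/N$ contains no regeneration site is at most $\e^{-ct}$, for $CT\leq t\leq cN$.
\end{enumerate}
\end{Th}

Let $\eps_N\to0$ slowly and let $C_1$ be large. A circuit $\gamma$ with $\A(\gamma)\geq N^2$ is \emph{regular} if
\begin{itemize}
\item[(R1)] $d_H(\gamma,\rho\partial K)\leq\eps_NN$;
\item[(R2)] its facets are shorter than $N^{2/3}T^{1/2}$, and it stays within $N^{1/3}T$ of $\CC(\gamma)$;
\item[(R3)] every sector of angle $C_1T/N$ contains a regeneration site.
\end{itemize}
A circuit of area at least $N^2$ that satisfies (R1) surrounds $(1-o(1))\rho K$. For such a circuit, translation invariance gives $\phi[\Gamma_0=\gamma-z]=\phi[\Gamma_0=\gamma]$ for each of the $(1+o(1))N^2$ lattice points $z$ inside $\gamma$. Hence, given $\hG=\gamma$, the point $-\mathrm{cen}(\Gamma_0)$ is uniform among these points, and
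\begin{equation}\label{eq:centre}
\phN[\hG=\gamma]\leq2N^2\,\frac{\phi[\Gamma_0=\gamma,\ \mathrm{cen}(\Gamma_0)=0]}{\phi[\A(\Gamma_0)\geq N^2]}.
\end{equation}
By~\eqref{eq:centre} and Theorem~\ref{th:hammond}, $\hG$ is regular with probability tending to $1$. Since $\partial K$ is smooth, (R1) also implies:
\begin{itemize}
\item[(R4)] every supporting line of $\CC(\gamma)$ at a point $z$ makes an angle $o(1)$ with the tangent to $\rho\partial K$ at the point nearest to $z$.
\end{itemize}

We next describe a single long connection. Given $x\in\Z^2$ of length $\ell$, we use orthonormal coordinates $(s,z)$, with $s$ along $x$ and $z$ pointing to the right of $x$. We write $\chi_x:=\chi(x/\ell)$. The following result is proved in Appendix~\ref{app:coupling}.

\begin{Prop}[Brownian approximation]\label{prop:coupling}
There is $\delta>0$ such that the following holds for $\ell$ large. The cluster of $0$ under $\phi[\,\cdot\mid0\leftrightarrow x]$ can be coupled with a process $Z$, which is $\sqrt{\chi_x}$ times a standard Brownian bridge on $[0,\ell]$ and vanishes elsewhere, so that outside an event of probability $\exp(-\ell^\delta)$:
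\begin{enumerate}[(i)]
\item $|Z|\leq\ell^{0.51}$, and $|Z(s)-Z(s')|\leq\ell^{0.35}$ whenever $|s-s'|\leq\ell^{0.65}$;
\item the cluster lies in $\mathrm{Tube}(Z):=\{-\ell^{0.6}\leq s\leq\ell+\ell^{0.6},\ |z-Z(s)|\leq\ell^{0.4}\}$;
\item along any open self-avoiding path from $0$ to $x$, the coordinate $s$ never falls more than $\ell^{0.6}$ below an earlier value.
\end{enumerate}
Moreover, the maximum $H$ of $|z|$ on the cluster satisfies $\PP[H\geq r]\leq\ell^C\e^{-cr^2/\ell}$ for $0\leq r\leq\ell$.
\end{Prop}

We only use it for $\ell\asymp N/M\asymp N^{2/3}T^3$. Define
\[
\kappa(x):=\frac{\chi_x\ell^3}{24\rho^2}\asymp T^9,\qquad P_x(s):=\frac{\chi_x\,s(\ell-s)}{2\rho}.
\]
As $\tau$ is the support function of $K$, its second derivative at $x/\ell$ in the $z$-direction is $1/\chi_x$. A Taylor expansion, with error $O(\ell^4/N^3)=o(1)$, gives
\begin{equation}\label{eq:arc}
\int_0^\ell P_x=2\rho\kappa(x),\qquad\tau(\text{graph of }P_x)=\tau(x)+\kappa(x)+o(1).
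\end{equation}
The same quantities appear on the Brownian side:
\begin{equation}\label{eq:gauss}
\mathrm{Var}\Big(\frac1\rho\int Z\Big)=2\kappa(x),\qquad\mathrm{Cov}\Big(Z(s),\frac1\rho\int Z\Big)=P_x(s).
\end{equation}

\subsection{A lower bound on the probability of the conditioning}

\begin{Prop}\label{prop:lower}
We have $\phi[\A(\Gamma_0)\geq N^2]\geq\exp(-2wN-CMT)$.
\end{Prop}

\begin{proof}
Take $M$ points equally spaced counterclockwise along $(\rho+M)\partial K$, and round them to lattice points $\bv_i$. Let $\mathbf P$ be the resulting polygon, with sides $x_i=\bv_{i+1}-\bv_i$ of lengths $\ell_i\sim\ell$. Before rounding, each arc of $(\rho+M)\partial K$ is a graph over its chord, with second derivative $-(\chi_{x_i}/\rho)(1+O(\ell/N))$. Rounding changes the area by $O(N)$ and the $\tau$-length by $O(M)$. Computing as in~\eqref{eq:arc},
\begin{align}
\A(\mathbf P)+2\rho\sum_i\kappa(x_i)&=w^2(\rho+M)^2+O(NT^9)\geq N^2+wMN,\label{eq:lb1}\\
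\sum_i\big(\tau(x_i)+\kappa(x_i)\big)&=2wN+O(M).\label{eq:lb2}
\end{align}
Let $E_i$ be the increasing event that $\bv_i$ is joined to $\bv_{i+1}$ by an open path in $\mathrm{Tube}(z_i)$, for some continuous $z_i$ supported in $[0,\ell_i]$ with $|z_i|\leq\ell_i^{0.51}$ and $\int z_i\geq2\rho\kappa(x_i)$. By~\eqref{eq:gauss}, $\int Z\geq2\rho\kappa(x_i)$ with probability at least $c\kappa(x_i)^{-1/2}\e^{-\kappa(x_i)}$, which is much larger than $\exp(-\ell_i^\delta)$. Proposition~\ref{prop:coupling} and~\eqref{eq:OZ} thus give $\phi[E_i]\geq N^{-1}\e^{-\tau(x_i)-\kappa(x_i)}$. By the FKG inequality and~\eqref{eq:lb2},
\[
\phi\Big[\bigcap_iE_i\Big]\geq\exp(-2wN-CMT).
\]
On this event the $M$ paths form a closed walk that winds around $0$. The component of $0$ in its complement is bounded, hence enclosed by an open circuit. This component contains the points inside $\mathbf P$ at distance more than $2\ell^{0.51}$ from $\mathbf P$. In the coordinates of the $i$-th side, it also contains
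\[
\{3\ell^{0.6}\leq s\leq\ell_i-3\ell^{0.6},\ -3\ell^{0.51}\leq z<z_i(s)-\ell_i^{0.4}\}.
\]
Its area is therefore at least $\A(\mathbf P)+\sum_i\int z_i-CM\ell^{1.4}$. Since $\ell^{1.4}=o(N)$, this exceeds $N^2$ by~\eqref{eq:lb1}.
\end{proof}

\subsection{A law of large numbers along the circuit}

By symmetry we assume that $\Ray$ has direction $(1,\omega)$ with $|\omega|\leq1$. Set $\sy(z):=z_2-\omega z_1$. For a regular circuit $\gamma$, let $\Pi_y(\gamma)$ be the picture obtained when $\Ray$ is replaced by the line $\{\sy=y\}$, oriented like $\Ray$. It is normalised with $\chi$ evaluated at the direction of its facet. Fix a $1$-Lipschitz function $F$ on pictures with values in $[0,1]$, and set
\[
\mu:=\E[F(\Pi)],\qquad F_j(\gamma):=\sup_{j\leq y<j+1}F(\Pi_y(\gamma))\quad(j\in\Z).
\]

\begin{Prop}\label{prop:lln}
Fix $0<\eps<1$ and a compact interval $J$ in the interior of $\sy(K)$. Then
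\[
\phN\Big[\hG\text{ is regular and }\sum_{j\in\rho J\cap\Z}\big(F_j(\hG)-\mu-\eps\big)\geq2\eps N\Big]\leq\exp(-cN^{1/3}/T).
\]
\end{Prop}

\subsubsection{Skeletons}

Let $\gamma$ be regular and let $C_2$ be large. For $i\in\Z/M\Z$, let $\bv_i$ and $\bv_i'$ be the first and last regeneration sites with argument in $[2\pi i/M+C_2T/N,\ 2\pi(i+1)/M]$. The list of these $2M$ points is the \emph{skeleton} of $\gamma$. There are at most $\e^{CMT}$ skeletons. We fix one, and write $x_i:=\bv_i'-\bv_i$, $\ell_i:=\Vert x_i\Vert$ and $\kappa_i:=\kappa(x_i)$.

The half-line from $0$ through a regeneration site $\bv$ meets $\gamma$ only at $\bv$. The part $\pi_i$ of $\gamma$ in the sector between $\bv_i$ and $\bv_i'$ is therefore a self-avoiding path from $\bv_i$ to $\bv_i'$. Also, a point of $\gamma$ at angular distance $\vartheta\leq c_0$ from $\bv$ is within $CN\vartheta$ of $\bv$. Hence $\ell_i\asymp N/M$, the diameter of $\pi_i$ is $O(\ell_i)$, and the arcs between consecutive $\pi_i$ have diameter $O(T)$. By (R2) and (R4), $x_i$ makes an angle $o(1)$ with the tangent to $\rho\partial K$ near $\bv_i$.

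Call a path \emph{$i$-admissible} if it is the piece $\pi_i$ of some regular circuit with this skeleton. For $C_2$ large, the regions covered by the $i$-admissible paths, for different $i$, are far enough apart for~\eqref{eq:mix} to apply. For such a path, let $a(\pi)$ be the area enclosed by $\pi$, $[0,\bv_i]$ and $[0,\bv_i']$, minus the area of the triangle $0\bv_i\bv_i'$. If $\mathbf P$ is the polygon through the skeleton, then
\begin{equation}\label{eq:split}
\A(\gamma)=\A(\mathbf P)+\sum_ia(\pi_i)+O(MT^2).
\end{equation}

Write $\fl_i:=\fl(\chi_{x_i})$ and $\fr_i:=\fr(\chi_{x_i})$. If $\sy(x_i)\leq0$, let $J_i:=\emptyset$. Otherwise, let $J_i$ be the set of integers $j\in\rho J$ such that $\{\sy=j\}$ meets $[\bv_i,\bv_i']$ at a distance $s_j\in[2T\fl_i,\ \ell_i-2T\fl_i]$ from $\bv_i$. Since $J$ is interior to $\sy(K)$, the chords with $J_i\neq\emptyset$ lie on the side of the droplet through which the lines exit, and they cross the lines at angles bounded below. The sets $J_i$ are thus disjoint, and they cover $\rho J\cap\Z$ except for $O(MTN^{2/3})=o(N)$ integers.

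For $j\in J_i$ and an $i$-admissible path $\pi$, let $f_j(\pi)$ be the maximum of $F_j(\gamma)$ over the regular circuits with this skeleton and $\pi_i=\pi$. Set
\[
S_i(\pi):=\sum_{j\in J_i}\big(f_j(\pi)-\mu-\eps\big).
\]
A circuit as in Proposition~\ref{prop:lln} satisfies $\sum_iS_i(\pi_i)\geq\eps N$.

\subsubsection{One piece}

Let $\overline F_T(f)$ be the supremum of $F$ over the pictures of the $T$-approximate facets of $f$. This functional is upper semicontinuous, depends only on $f|_{[-T,T]}$, and is unchanged when an affine function is added to $f$. By Lemma~\ref{lem:stab},
\begin{equation}\label{eq:Fbar}
\limsup_{T\to\infty}\E\big[\overline F_T(X)\big]\leq\mu.
\end{equation}
Fix $i$, write $\ell=\ell_i$, and apply Proposition~\ref{prop:coupling} to the connection from $\bv_i$ to $\bv_i'$. Let $Z_j(s):=Z(s_j+\fl_is)/\fr_i$.

\begin{Claim}\label{claim:geom}
Suppose that (i)--(iii) of Proposition~\textup{\ref{prop:coupling}} hold. Then, uniformly over the open $i$-admissible paths $\pi$ and over $j\in J_i$,
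\[
a(\pi)=\int Z+o(N),\qquad f_j(\pi)\leq\overline F_T(Z_j)+o(1).
\]
\end{Claim}

\begin{proof}
Close $\pi$ and the graph of $Z$ into loops by means of the chord. Their winding numbers take values in $\{-1,0,1\}$, and integrate to $a(\pi)$ and $\int Z$. The two curves are homotopic in the tube, so the winding numbers agree outside it. The tube has area $O(\ell^{1.4})=o(N)$, which proves the first assertion.

Let $\gamma$ be regular with this skeleton and $\pi_i=\pi$, and let $j\leq y<j+1$. The line $\{\sy=y\}$ crosses $\pi$, and by transversality it does so within $O(\ell^{0.51})$ of the point $(s_j,0)$. By (R2) and (R4), the line leaves the hull within $O(N^{1/3}T)$ of this crossing. The exit point and $\xm$ are thus within $O(\ell^{0.51})$ of $(s_j,0)$. By (R2), $\bg$ and $\bd$ are within $2N^{2/3}T^{1/2}$ of $(s_j,0)$. This point is at distance at least $cTN^{2/3}$ from the sides of the sector. So $\xm$, $\bg$ and $\bd$ lie on $\pi$. The arc from $\bg$ to $\bd$ visits no other extreme point of the hull, so it is a subpath of $\pi$.

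The line through $\bg$ and $\bd$ leaves $(0,0)$ and $(\ell,0)$ on the same side. It is therefore the graph $z=\psi(s)$ of an affine function with slope $O(\ell^{0.51}N^{-2/3})=O(N^{-0.32})$, and $\pi$ lies below it. Every $s\in[0,\ell]$ is the first coordinate of a point of $\pi$. By~(ii), $\psi\geq Z-\ell^{0.4}$ on $[0,\ell]$, and $\psi\leq Z+\ell^{0.4}$ at the first coordinates $g<d$ of $\bg$ and $\bd$. Since $\ell^{0.4}=o(\fr_i/T)$ and $\ell^{0.6}=o(\fl_i/T)$, the triple $(g,d,\psi)$ rescales to a $T$-approximate facet of $Z_j$.

It remains to compare its picture with $\Pi_y(\gamma)$. The first coordinate of the arc covers $[g,d]$, and by~(iii) it stays in $[g-\ell^{0.6},d+\ell^{0.6}]$. Over a distance $O(\ell^{0.6})$, both $Z$ and $\psi$ vary by $o(N^{1/3})$. Passing to the frame of the facet is a rotation by an angle $O(N^{-0.32})$, which changes $\chi$ by a factor $1+O(N^{-0.32})$, while the rescaled picture has size $O(N^{0.01})$. The two pictures are therefore within $o(1)$, and $F$ is Lipschitz.
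\end{proof}

\begin{Lemma}\label{lem:piece}
There is $\zeta\asymp(TN^{2/3})^{-1}$, independent of $i$ and of the skeleton, such that
\begin{align}
\phi\Big[\max_\pi\exp\big(a(\pi)/\rho+\zeta S_i(\pi)\big)\Big]&\leq2\,\e^{-\tau(x_i)+\kappa_i},\label{eq:piece1}\\
\phi\Big[\max_\pi\exp\big(\eta\,a(\pi)/\rho\big)\Big]&\leq2\,\e^{-\tau(x_i)+\eta^2\kappa_i}\qquad(\eta\in\{0,3\}).\label{eq:piece2}
\end{align}
The maxima are over the open $i$-admissible paths, and they equal $0$ if there is none.
\end{Lemma}

\begin{proof}
By~\eqref{eq:OZ}, it suffices to bound the expectations given $\bv_i\leftrightarrow\bv_i'$. We first discard the exceptional event of Proposition~\ref{prop:coupling}. We have $\zeta|S_i|=O(T^2)$. Also $|a(\pi)|$ is at most the area of the convex hull of $\pi$, hence at most $C\ell\min(H,\ell)$. By the tail bound on $H$, the variables in~\eqref{eq:piece1} and~\eqref{eq:piece2} have conditional second moments at most $\exp(CT^9)$. By the Cauchy--Schwarz inequality, the exceptional event contributes at most $\exp(CT^9-\ell^\delta/2)=o(1)$.

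Outside this event we use Claim~\ref{claim:geom}. Then~\eqref{eq:piece2} follows from~\eqref{eq:gauss}. For~\eqref{eq:piece1}, the Cameron--Martin formula and~\eqref{eq:gauss} show that the weight $\exp(\int Z/\rho-\kappa_i)$ shifts $Z$ by $P_{x_i}$. By~\eqref{eq:scales}, $\chi_{x_i}\fl_i=\fr_i^2$ and $\fl_i\fr_i=2\rho$. After the shift, each $Z_j$ is thus a copy of $X$ on $[-T,T]$, up to an affine function. Let $\xi_j\in[0,1]$ be the value of $\overline F_T(Z_j)$ after the shift. By~\eqref{eq:Fbar}, it remains to prove
\begin{equation}\label{eq:hoeff}
\E\Big[\exp\Big(\zeta\sum_{j\in J_i}(\xi_j-\E\xi_j)\Big)\Big]\leq\exp(\zeta\eps|J_i|/2).
\end{equation}
Write the bridge as a Brownian motion minus a linear function. Then $\xi_j$ depends only on the increments of this motion within $T\fl_i$ of $s_j$. Since $s_{j+1}-s_j\geq2^{-1/2}$, the $\xi_j$ in a given residue class modulo $n_0:=\lceil CTN^{2/3}\rceil$ are independent. H\"older's inequality over the $n_0$ classes, followed by Hoeffding's lemma, bounds the left side of~\eqref{eq:hoeff} by $\exp(\zeta^2n_0|J_i|/8)$. We take $\zeta:=\eps/n_0$.
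\end{proof}

\subsubsection{Putting the pieces together}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:lln}}]
Let $\mathcal E$ be the event that $\Gamma_0$ is regular, has the fixed skeleton, and satisfies $\sum_iS_i(\pi_i)\geq\eps N$. We show that
\begin{equation}\label{eq:goal}
\log\phi[\mathcal E]\leq-2wN-cN^{1/3}/T.
\end{equation}
Since $MT=o(N^{1/3}/T)$, the result then follows from~\eqref{eq:centre}, Proposition~\ref{prop:lower} and a union bound over skeletons. Put $\Delta:=\A(\mathbf P)-N^2$. By~\eqref{eq:split}, $\sum_ia(\pi_i)\geq-\Delta-o(N)$ on $\mathcal E$.

Suppose first that $|\Delta|\leq N^{3/2}$. Markov's inequality, \eqref{eq:mix} and~\eqref{eq:piece1} give
\[
\log\phi[\mathcal E]\leq-\sum_i\tau(x_i)+\sum_i\kappa_i+\frac\Delta\rho-\zeta\eps N+O(M).
\]
Let $\mathbf c$ be obtained from $\mathbf P$ by replacing each side $[\bv_i,\bv_i']$ with the graph of $P_{x_i}$. The argument increases along $\mathbf c$, so this curve is simple. By~\eqref{eq:arc},
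\[
\A(\mathbf c)=N^2+\Delta+2\rho\sum_i\kappa_i,\qquad\tau(\mathbf c)=\sum_i\tau(x_i)+\sum_i\kappa_i+O(MT).
\]
The terms $\kappa_i$ cancel upon substitution, and~\eqref{eq:wulff} yields
\begin{align*}
\log\phi[\mathcal E]&\leq-\tau(\mathbf c)+\frac{\A(\mathbf c)-N^2}{\rho}-\zeta\eps N+O(MT)\\
&\leq-2wN+\frac{(\A(\mathbf c)^{1/2}-N)^2}{\rho}-\zeta\eps N+O(MT).
\end{align*}
As $|\A(\mathbf c)-N^2|\leq2N^{3/2}$, the fraction in the last line is $O(1)$. Since $\zeta N\asymp N^{1/3}/T$, this proves~\eqref{eq:goal}.

Suppose now that $|\Delta|>N^{3/2}$. Using~\eqref{eq:piece2} instead, and applying~\eqref{eq:wulff} to $\mathbf P$,
\[
\log\phi[\mathcal E]\leq-2w(N^2+\Delta)^{1/2}+\eta\Delta/\rho+O(MT^9).
\]
If $\Delta>0$, take $\eta=0$. If $\Delta<0$, take $\eta=3$ and use $(N^2+\Delta)^{1/2}\geq N+\Delta/N$. In both cases the right side is at most $-2wN-cN^{1/2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:fk}}

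Given a regular $\hG$, the origin of the original configuration sits at a uniform lattice point $U_N$ inside $\hG$, and the picture in the theorem is $\Pi_N:=\Pi_{\sy(U_N)}(\hG)$. For $y\in\sy(K)$, let $k(y)$ be the horizontal extent of the chord $K\cap\{\sy=y\}$, and let $\bu(y)$ be the tangent to $\partial K$ at its exit point. The strip $\{j\leq\sy<j+1\}$ contains exactly one lattice point in each column. By (R1), it therefore contains $U_N$ with probability $(k(j/\rho)+o(1))/(\rho w^2)$. When it does, $\bu_N=\bu(j/\rho)+o(1)$ by (R4). Both estimates are uniform for $j/\rho$ in a compact subset of the interior of $\sy(K)$.

Let $\varphi\geq0$ be continuous on the unit circle. Discard two short intervals at the ends of $\sy(K)$, and split the rest into finitely many intervals on which $k(\cdot)\varphi(\bu(\cdot))$ is almost constant. Applying Proposition~\ref{prop:lln} to each of them, with $\eps$ arbitrarily small, we get
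\[
\limsup_{N\to\infty}\phN\big[\varphi(\bu_N)F(\Pi_N)\big]\leq\frac{\mu}{w^2}\int k(y)\varphi(\bu(y))\,\dd y=\E[\varphi(\bu)]\,\E[F(\Pi)].
\]
The same estimates show that $\bu_N\to\bu$ in law, so replacing $F$ by $1-F$ gives the matching lower bound. Hence $(\bu_N,\Pi_N)\to(\bu,\Pi)$, with independent components. Remark~\ref{rem:LR}, applied to the triangle with apex $\mathrm{cen}(\Gamma_0)$, gives the last assertion. \qed

\appendix

\section{Computations on independent steps}\label{app:llt}

\begin{proof}[Proof of Lemma~\textup{\ref{lem:llt}}]
The variance of $\xi\cdot\tilde V_J$ is comparable to $N^{-1}\sum_{k\in J}(\xi_1+\xi_2(k+\frac12)/N)^2$, hence to $\Vert\xi\Vert^2$. For $\vartheta\in[-\pi,\pi]^2$,
\[
\big|\E\,\e^{i\vartheta\cdot V_J}\big|\leq\e^{-cS},\qquad S:=\sum_{k\in J}\Big(1-\cos\big(\vartheta_1+(k+\tfrac12)\vartheta_2\big)\Big).
\]
Keeping $n\geq N/C_0$ consecutive terms, we find
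\[
S\geq n-\Big|\frac{\sin(n\vartheta_2/2)}{\sin(\vartheta_2/2)}\Big|\geq c\min(N,N^3\vartheta_2^2).
\]
If $4C_0N|\vartheta_2|\leq|\vartheta_1|$, every phase is within $|\vartheta_1|/2$ of $\vartheta_1$, so $S\geq cN\vartheta_1^2$. In all cases $S\geq c\min(N,\,N\vartheta_1^2+N^3\vartheta_2^2)$. Part~(i) follows from Fourier inversion, Lyapunov's central limit theorem and dominated convergence.

For~(ii), let $\mathcal L(\xi):=\log\E\exp(\xi\cdot(\tilde V_J-\E\tilde V_J))$. For $\Vert\xi\Vert\leq\sqrt N$, the tilted signs satisfy the hypotheses with a larger $C_0$, so the Hessian of $\mathcal L$ has its eigenvalues in $[c,C]$. If $r\leq c\sqrt N$, the convex function $\mathcal L(\xi)-\xi\cdot(\tilde z-\E\tilde V_J)$ thus attains its minimum at some $\xi$ with $\Vert\xi\Vert\leq Cr$. The tilted measure $\PP_\xi$ gives $V_J$ the mean $z$. As $\mathcal L\geq0$, we have $\PP[V_J=z]\geq\e^{-r\Vert\xi\Vert}\PP_\xi[V_J=z]$, and part~(i) concludes.
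\end{proof}

\section{Brownian approximation of a long cluster}\label{app:coupling}

\subsection{A renewal representation}

We view the cluster $\mathsf C$ of $0$ as a subset of the plane. Given a cone $Y$ and $x\in\mathsf C$, a vertex $v$ of $\mathsf C$ is a \emph{cone point} if $0\in v-Y$, $x\in v+Y$ and $\mathsf C\subset(v-Y)\cup(v+Y)$. We use the following result of~\cite[Sections~1.2, 2.9 and~2.10]{CIV}. For every $t\in\partial K$ there is a closed convex cone $Y$, on which $t\cdot z\geq c\Vert z\Vert$, such that for all $x$,
\begin{equation}\label{eq:cone}
\phi[0\leftrightarrow x,\ \mathsf C\text{ has at most }c\Vert x\Vert\text{ cone points}]\leq C\e^{-t\cdot x-c\Vert x\Vert}.
\end{equation}
The next lemma turns this into a product structure. The idea of sampling a random memory for each piece is that of Ott and Velenik~\cite{OV}. We give the proof because we need the statement in every direction.

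A \emph{block} is a finite connected subgraph of $\Z^2$, taken up to translation, with an entry vertex, an exit vertex and possibly some marks. Its displacement $\Delta$ is the vector from entry to exit.

\begin{Lemma}\label{lem:renewal}
Fix $t\in\partial K$. There are four families of weighted blocks, called whole, initial, middle and final, with the following properties.
\begin{enumerate}[(i)]
\item Consider the strings of total displacement $x$ that consist either of one whole block, or of an initial block, $n\geq0$ middle blocks and a final block. Weight each string by the product of the weights of its blocks. The image of this measure under concatenation is $\phi[\mathsf C\in\cdot\,,\ 0\leftrightarrow x]$, and the junctions are distinct cone points.
\item In each family, the sum of $\mathrm{weight}\times\e^{t\cdot\Delta+c\,\mathrm{diam}}$ is finite for some $c>0$.
\end{enumerate}
\end{Lemma}

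\begin{proof}
A cluster without cone points is a whole block, weighted by its probability. Cut any other cluster $\gamma$ at its cone points, into pieces $\gamma_0,\dots,\gamma_n$. Since $Y$ is a convex cone, any first piece, intermediate pieces and last piece can be glued together, and the cone points of the result are exactly the junctions. Let $N_k$ be the event that all edges touching $\gamma_k$ are closed. Closing the edges of $\gamma$ gives
\[
\phi[\mathsf C=\gamma]=\phi\Big[\bigcap_kN_k\Big]\prod_k\Big(\frac p{1-p}\Big)^{|E(\gamma_k)|}q^{1-|V(\gamma_k)|}.
\]
For $0\leq j\leq k$, let $h_{k,j}:=\phi[N_k\mid N_{k-1}\cap\dots\cap N_{k-j}]$, and let $h_{k,-1}:=0$. Then $\phi[\bigcap N_k]=\prod h_{k,k}$, and $h_{k,j}$ increases with $j$ by the FKG inequality. Moreover,
\begin{equation}\label{eq:memory}
h_{k,j}/h_{k,k}\geq\exp(-C\e^{-cj}).
\end{equation}
To see this, close the edges $e$ touching $\gamma_k$ one at a time. Each conditional probability is at least $1-p$. By the usual monotone coupling, conditioning also on $N_0\cap\dots\cap N_{k-j-1}$ raises it by at most the $\phi$-probability that $e$ is connected to the edges involved in that event. If $v$ is the entry of $\gamma_k$, the cone condition places those edges at distance at least $c(j+\mathrm{dist}(e,v))-C$ from $e$. Exponential decay and summation over $e$ give~\eqref{eq:memory}.

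Give each piece a mark $j_k\in\{0,\dots,k\}$, and replace the factor $h_{k,k}$ by $h_{k,j_k}-h_{k,j_k-1}\geq0$. Summing over the marks restores the original weight. Say that there is a \emph{cut} before piece $k\geq1$ if $j_{k+i}\leq i$ for all $i\geq0$. The blocks are the marked strings delimited by the cuts. The factor attached to a marked piece depends only on its own block, which proves~(i).

Given the pieces, the marks are independent. By~\eqref{eq:memory}, they are dominated by i.i.d.\ variables with distribution function $\exp(-C\e^{-cj})$. For these variables, a given position is a cut with probability at least $c$. If it is not, the first violation occurs at a distance with an exponential tail, and we may try again independently just after it. A string of $n$ pieces thus has no cut with probability at most $C\e^{-cn}$.

The blocks of a given family with underlying graph $\gamma$ have total weight $\phi[\mathsf C=\gamma]$ times this probability. Use~\eqref{eq:cone} when $\gamma$ has few pieces, and~\eqref{eq:OZ} otherwise. We find that the blocks of displacement $x$ have total weight at most $C\e^{-t\cdot x-c\Vert x\Vert}$. Those that also have diameter at least $r$ have weight at most $C\e^{-cr}$, by exponential decay. These two bounds give~(ii).
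\end{proof}

For $t'$ near $t$, let $\mathcal Z(t')$ be the sum of $\mathrm{weight}\times\e^{t'\cdot\Delta}$ over the middle blocks. This function is analytic, and the analogous sums for the other families are finite. By~(i), the series $\sum_x\e^{t'\cdot x}\phi[0\leftrightarrow x]$ converges exactly when $\mathcal Z(t')<1$. By~\eqref{eq:OZ}, it converges in the interior of $K$ and diverges outside $K$. Hence $\mathcal Z=1$ on $\partial K$ near $t$, and for such $t'$ the tilted weights form a probability measure $\PP_{t'}$ on middle blocks. Let $\bu$ be the outer normal to $K$ at $t'$. By symmetry, the curvature there is $\chi(\bu)$. Differentiating the identity $\mathcal Z=1$ once and twice along $\partial K$ gives
\begin{equation}\label{eq:variance}
\E_{t'}[\Delta\cdot\bu^\perp]=0,\qquad\E_{t'}\big[(\Delta\cdot\bu^\perp)^2-\chi(\bu)\,\Delta\cdot\bu\big]=0.
\end{equation}
Finitely many such neighbourhoods cover $\partial K$, so the constants below are uniform in the direction.

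\subsection{Proof of Proposition~\ref{prop:coupling}}

Let $\bu=x/\ell$, and let $t'\in\partial K$ have outer normal $\bu$, so that $t'\cdot x=\tau(x)$. Sample the conditioned cluster as a string of blocks. It has $n\leq C\ell$ middle blocks, with displacements $\Delta_1,\dots,\Delta_n$. By~\eqref{eq:OZ}, the string is a single whole block with probability at most $\e^{-c\ell}$. Also by~\eqref{eq:OZ}, its law restricted to a given $n$ is at most $C\ell^{1/2}$ times the product of $\PP_{t'}^{\otimes n}$ and of two finite measures for the end blocks. All these measures have exponential tails for the diameter. The bound on $H$ now follows from~\eqref{eq:variance}, Bernstein's inequality and a union bound.

In the same way, by truncation, Hoeffding's inequality and~\eqref{eq:variance}, the following holds outside an event of stretched exponentially small probability:
\begin{equation}\label{eq:goodblocks}
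\text{all blocks have diameter at most }\ell^{0.01},\qquad\Theta:=\sum_i(\Delta_i\cdot\bu^\perp)^2=\chi_x\ell+O(\ell^{0.55}).
\end{equation}
This event does not depend on the order of the middle blocks. If it fails, we take $Z$ independent of the cluster. Otherwise we condition on the end blocks and on the multiset of middle blocks. The order of the latter is then uniform. We generate it by giving them independent uniform labels in $[0,\ell]$, and we give the end blocks the labels $0$ and $\ell$.

There are at most $C\ell^{0.02}$ possible displacements $v$. Let $n_v$ be the number of middle blocks with displacement $v$, and let $n_v(s)$ count those with label at most $s$. The Koml\'os--Major--Tusn\'ady theorem~\cite{KMT} provides independent standard Brownian bridges $\beta_v$ on $[0,\ell]$ such that
\[
\PP\Big[\sup_s\big|n_v(s)-n_vs/\ell-(n_v/\ell)^{1/2}\beta_v(s)\big|>C\log\ell+r\Big]\leq C\e^{-cr}.
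\]
Take $r=\ell^{0.01}$. Outside a stretched exponentially unlikely event, every point of a block with label $s$ is then equal to
\[
s\bu+\sum_vv\,(n_v/\ell)^{1/2}\beta_v(s)+O(\ell^{0.04}).
\]
With $\bu^\perp$ the direction of the $z$-axis, define
\[
Z:=(\chi_x/\Theta)^{1/2}\sum_v(v\cdot\bu^\perp)\,n_v^{1/2}\beta_v.
\]
This process has the required law. By Gaussian estimates, (i) holds and $\sup|\beta_v|\leq\ell^{0.51}$ for all $v$, again up to a stretched exponentially unlikely event. By~\eqref{eq:goodblocks}, a point of a block with label $s$ then has coordinates
\[
\big(s+O(\ell^{0.54}),\ Z(s)+O(\ell^{0.06})\big).
\]
Together with~(i), this gives~(ii). Finally, the junctions are cut vertices, so a self-avoiding path from $0$ to $x$ visits the blocks in the order of their labels. This gives~(iii). \qed

\end{document}
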